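\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\setlist{itemsep=0pt,topsep=2pt}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\col}{\mathrm{col}}

\title{The clustered chromatic number of graphs\\ with large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alon, Ding, Oporowski, and Vertigan showed that $t$ colors do not suffice to color the vertices of every graph of maximum degree $4t-2$ with monochromatic components of bounded order. Haxell, Szab\'o, and Tardos showed that, for large $t$, they do suffice for maximum degree $(3+\varepsilon)t$, where $\varepsilon$ is a small constant. We close this gap for all sufficiently large $t$ by proving that $t$ colors suffice for maximum degree $4t-3$. Thus the clustered chromatic number of the graphs of maximum degree $\Delta$ is exactly $\lfloor(\Delta+6)/4\rfloor$ when $\Delta$ is large.

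We split the graph into a part which is close to a line graph and a remainder. The remainder is colored by a random elimination process. The first part is colored in the dual setting, by orienting a multigraph.
\end{abstract}

\section{Introduction}

A vertex coloring has \emph{clustering} $C$ if every monochromatic component has at most $C$ vertices. Let $\chi_\star(\Delta)$ be the least $t$ for which there is a constant $C$ such that every graph of maximum degree at most $\Delta$ has a $t$-coloring with clustering $C$. The following bounds date from 2003, and we know of no published improvement.

\begin{theorem}\label{thm:old}~
\begin{enumerate}
\item \textup{(Alon, Ding, Oporowski, Vertigan \cite{ADOV})} For all $\Delta\ge2$, $\chi_\star(\Delta)\ge\lfloor(\Delta+6)/4\rfloor$.
\item \textup{(Haxell, Szab\'o, Tardos \cite{HST})} For all $\Delta\ge3$, $\chi_\star(\Delta)\le\lceil(\Delta+1)/3\rceil$. Furthermore, there exists $\varepsilon>0$ such that $\chi_\star(\Delta)\le(1/3-\varepsilon)\Delta$ for large $\Delta$.
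\end{enumerate}
\end{theorem}

This leaves the following problem, which is discussed in Wood's survey \cite{W}.

\begin{problem}\label{prob}
Determine $\chi_\star(\Delta)$.
\end{problem}

We solve Problem \ref{prob} for all but finitely many $\Delta$.

\begin{theorem}\label{thm:main}
There exists $t_0$ such that for all $t\ge t_0$ there exists $C$ such that every graph of maximum degree at most $4t-3$ has a $t$-coloring with clustering $C$.
\end{theorem}

\subsection{Corollaries}

If $t=\lfloor(\Delta+6)/4\rfloor$, then $\Delta\le4t-3$. So Theorems \ref{thm:old}(i) and \ref{thm:main} give the following.

\begin{corollary}
For all sufficiently large $\Delta$, $\chi_\star(\Delta)=\lfloor(\Delta+6)/4\rfloor$.
\end{corollary}

Linial, Matou\v sek, Sheffet, and Tardos \cite[open problem 7]{LMST} asked how large a monochromatic component can be forced in $t$-colorings of $n$-vertex graphs of maximum degree $d$, when $(3+\varepsilon)t<d<4t-2$. For large $t$, Theorem \ref{thm:main} shows that the answer is bounded independently of $n$ in this entire range.

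\subsection{Methods}

Our basic step gives a color to a vertex, withholds that color from about half of its neighbors, and turns the other half into a clique. This extends the series reductions used for fragmenting graphs, as in Edwards and Farr \cite{EF}. We analyze it with martingale weights in the manner of Johansson \cite{J} and of Martinsson and Steiner \cite{MS}.

The resulting process loses a lower order term, which we cannot afford on line graphs. We therefore treat the near-cliques separately, following the general plan of Molloy and Reed \cite{MR}, whose book also describes the semi-random method and the concentration inequalities that we use. Our last recoloring step adapts the strong coloring arguments of Haxell \cite{H2} and of Aharoni, Berger, and Ziv \cite{ABZ}.

\subsection{Outline of Paper}

In Section \ref{sec:dual} we split the vertices into sets $A$ and $B$, and view $A$ as the edge set of a multigraph $H$. In Section \ref{sec:ex} we recall the example showing that Theorem \ref{thm:main} is tight. Section \ref{sec:main} contains the proof. We orient part of $H$, precolor a small part of $A$, color $B$, and finally color the rest of $A$.

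\section{The dual multigraph}\label{sec:dual}

Fix constants, each sufficiently small in terms of the earlier ones,
\[
1\gg p\gg\varepsilon\gg\beta\gg\psi\gg\xi\gg\mu\gg\nu\gg\zeta\gg\delta\gg\tau\gg\gamma\gg\eta\gg\gamma'\gg\rho\gg\tfrac1L\gg\gamma''\gg\tfrac1t .
\]
The notation $O(\cdot)$, $\Omega(\cdot)$ hides absolute constants, $o(\cdot)$ refers to $t\to\infty$, and \emph{bounded} means bounded in terms of $t$. We omit inessential floors. For numbers $f_x$ and a set $T$, we write $f(T)=\sum_{x\in T}f_x$. Fix a graph $G$ of maximum degree at most $4t-3$.

\subsection{Nodes}

A \emph{core} is a set $K$ of between $(2-\zeta)t$ and $(2+\zeta)t$ vertices which contains at most $\zeta t^2$ nonadjacent pairs and satisfies $\sum_{x\notin K}|N(x)\cap K|^2\le\zeta t^3$. For cores $K,K'$ with $m=|K\cap K'|$ and $r=|K'\setminus K|$, Cauchy--Schwarz gives $mr-\zeta t^2\le(r\zeta t^3)^{1/2}$. So their intersection or their symmetric difference has size at most $\nu t/3$.

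Fix a maximal family of cores whose pairwise intersections have size at most $\nu t/3$. A vertex is a \emph{member} of a core $Q$ of this family if it has at most $\xi t$ non-neighbors in $Q$. No vertex is a member of three. Let $A_0$ be the set of vertices which are members of two.

While some core of the family has fewer than $t/4$ undiscarded members in $A_0$, discard it together with these members. The surviving cores are called \emph{nodes}. Let $A$ be the set of surviving vertices of $A_0$, and let $B=V(G)\setminus A$. For $z\in A_0\setminus A$, let $K^-(z)$ be the core with which $z$ was discarded and let $K^+(z)$ be its other core.

Let $H$ be the multigraph on the nodes in which each $v\in A$ is an edge joining its two nodes. We call $v$ a \emph{twin} if it has a parallel edge, and \emph{simple} otherwise. Let $A_Q$ be the set of edges of $H$ at $Q$ and let $m_Q$ be the number of twins in $A_Q$. The node $Q$ is \emph{rich} if $m_Q\ge\xi t$, and \emph{thick} if $A_Q$ has fewer than $t/8$ simple vertices. Note that a thick node has $m_Q\ge t/8$.

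\subsection{Guests and irregular edges}

A vertex $z\in B$ is a \emph{guest} of $Q$, and $Q$ is a node \emph{of} $z$, if $|A_Q\setminus N(z)|\le\varepsilon t$. Let $B_Q$ be the set of guests of $Q$, and put
\[
a_Q=|A_Q|/t\ge1/4,\qquad b_Q=|B_Q|/t,\qquad s_Q=a_Q+b_Q .
\]
We call $Q$ \emph{light} if $b_Q<\eta$, and \emph{heavy} otherwise. An edge of $G$ meeting $A$ is \emph{irregular} if it lies in no set $A_Q\cup B_Q$. Let $\iota_v$ be the number of irregular edges at $v$, and let $I_Q=\iota(A_Q)/t$.

A vertex $z\in B$ is \emph{ample} if it has at least $\xi t$ neighbors in each of two sets $A_Q$. With sums over the nodes of $z$, define
\begin{gather*}
j_z=\frac1t\sum_Q|A_Q\setminus N(z)|,\qquad j'_z=\frac1t\sum_Q|B_Q\setminus N(z)|,\qquad x_z=\frac{\iota_z}t,\\
e_z=j_z+\mu\one_{z\text{ ample}},\qquad \sigma_z=e_z+j'_z+x_z+(4-d(z)/t).
\end{gather*}

\begin{observation}\label{obs}~
\begin{enumerate}
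\item The set $A_Q\cup B_Q$ differs from $Q$ in at most $\nu t/3$ vertices. So $|s_Q-2|\le\nu$, and two such sets share at most $\nu t$ vertices.
\item Each $v\in A_Q$ has at most $2\xi t$ non-neighbors in $A_Q\cup B_Q$, and $\iota_v\le3\xi t$.
\item At most $\nu t$ vertices of $B\setminus B_Q$ have at least $\xi t$ neighbors in $A_Q$.
\item Each $z\in B$ has at most $33$ nodes. If it has at least two, then $j_z+j_z'\ge\xi/2$. If it is ample, then $\sigma_z\ge\xi/2$.
\end{enumerate}
\end{observation}

\begin{proof}
All but $O(\zeta t/\xi)$ vertices of $Q$ are members, and $O(\zeta t/\xi^2)$ vertices outside $Q$ have at least $\xi t/2$ neighbors in $Q$. Hence every member in $B$ is a guest, and every guest has at least $t/5$ neighbors in $Q$. This gives (i)--(iii). The bound $33$ follows from $a_Q\ge1/4$. A vertex of $B$ is not a member of two nodes, which gives the second part of (iv). Finally, if $z$ has $\xi t$ neighbors in $A_Q$ and $z\notin B_Q$, then all but $33\nu t$ of these edges are irregular.
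\end{proof}

\section{Examples}\label{sec:ex}

The example behind Theorem \ref{thm:old}(i) shows what must be achieved on $H$.

\begin{example}[\cite{ADOV}]
For all $t\ge1$ and $g\ge3$, there is a $(4t-2)$-regular graph in which every $t$-coloring has a monochromatic component of order at least $g$.
\end{example}

\begin{proof}
Take the line graph of a $2t$-regular graph of girth at least $g$ on $n$ vertices. Some color is used on at least $n$ of the $tn$ edges, and these edges contain a cycle.
\end{proof}

So a color can be used about once per node. We will orient $H$ and give distinct colors to the edges leaving each node. The orientation exists for the following reason. If $G$ were the line graph of a simple graph, then adjacent nodes would satisfy $s_Q+s_{Q'}\le4-1/t$, and
\begin{equation}\label{eq:hm}
\frac1s=1-\frac s4+\frac{(s-2)^2}{4s}
\end{equation}
would give $1/s_Q+1/s_{Q'}\ge1+1/(4t)$. This leaves only a fraction of one color to spare at each node, so we must control errors to that precision, at least on average over neighboring nodes.

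\section{Proof of the main result}\label{sec:main}

\subsection{General lemmas}

We use the local lemma in the following form. Suppose each bad event $\mathcal E$ depends on $|\mathcal E|$ of a set of independent variables, and for every variable the sum of $2^{|\mathcal E|}\PP(\mathcal E)$ over the events depending on it is at most $1/2$. Then all bad events can be avoided.

An event is \emph{very likely} if it fails with probability $t^{-\omega(1)}$. Except where noted, each very likely event below shares variables with only polynomially many (in $t$) of the others in the same experiment. By the symmetric local lemma we may then fix an outcome in which all of them hold, and we do so without comment.

\begin{theorem}[Haxell \cite{H1}]\label{thm:hax}
If the vertices of a graph of maximum degree at most $D$, where $D\ge1$, are partitioned into sets of size at least $2D$, then some independent set meets every part.
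\end{theorem}

A \emph{weighted graph} $\Gamma$ has numbers $W_v,\theta_v>0$ at each vertex. Put $R_v=\theta_v+W(N_\Gamma(v))$ and $\hat R_v=\max\{R_v,1\}$. The next lemma produces one color class.

\begin{lemma}\label{lem:sample}
There is a function $k$ such that the following holds. Let $0<\alpha\le\alpha'<1$ and let $\Gamma$ be a weighted graph in which all $W_v$ are sufficiently small in terms of $\alpha$. Then there is a random set $S\subseteq V(\Gamma)$, with some vertices called \emph{terminal} and some called \emph{tame}, such that:
\begin{enumerate}
\item Each component of $\Gamma[S]$ has at most one terminal, and its vertices are pairwise within distance $k(\alpha)$ in $\Gamma$.
\item $\PP(v\in S)\ge(4/\hat R_v-\alpha)W_v$ and $\PP(v\text{ is terminal})\ge(4\theta_v/\hat R_v^2-\alpha)W_v$. The same bounds hold with $\alpha'$ in place of $\alpha$ if we also require $v$ to be tame.
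\item $S$ lies in a random set containing each $v$ independently with probability at most $k(\alpha)W_v$. The same holds for the set of tame vertices with $k(\alpha')$.
\end{enumerate}
The outcome at $v$ is determined by independent variables attached to the vertices within distance $k(\alpha)$ of $v$.
\end{lemma}

\begin{proof}
Let $m=\lceil100/\alpha\rceil$ and let $h>0$ be tiny. In this proof implicit constants may depend on $m$. We repeat the following step $m/h$ times.

First delete all vertices with $R_v>m^3$ and recompute $R$. Then activate each $z$ independently with probability $hW_z$. Write $s=\theta_z/R_z$. With probability $s$, an activated $z$ is \emph{closing} and sets $Y_z=\emptyset$. Otherwise it puts each neighbor in $Y_z$ independently with probability $\min\{1,1/(2-2s)\}$. Put $z$ in $S$ if no neighbor of $z$ is activated, as a terminal if it is closing. For every activated $z$, make $Y_z$ a clique and delete $N[z]\setminus Y_z$. Finally, multiply the weight of each survivor $v$ by $e^{-hR_v/4}/\PP(v\text{ survives})$.

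The neighbors of $z\in S$ which enter $S$ later lie in the clique $Y_z$, so they enter at distinct times. Call the first of them the parent of $z$. By induction the others are ancestors of $z$. Terminals have no parent, the depth is at most $m/h$, and added edges join vertices at distance at most $2^{m/h}$. This proves (i). Weights grow by a factor of at most $e^{2m^4}$ in total, which proves (iii) for $S$.

Given that $z$ is activated, two fixed neighbors of $z$ are both in $Y_z$ with probability at most $1/(4-4s)$, and are both outside $Y_z$ with probability at most $1/(4-4s)$. Indeed, equality holds if $s\le1/2$, and otherwise the probabilities are $1-s$ and $s$.

Now condition on $v$ surviving a step. For every $u\ne v$, the expected contribution of $u$ to the new value of $R_v$ is, to first order in $h$, at most
\[
W_u(1-hR_u/4)\one_{u\in N(v)}+hW_u\sum_{z\in N(u)\cap N(v)}\frac{W_z}{4-4\theta_z/R_z}.
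\]
The last term accounts for simultaneous deletion if $u\in N(v)$, and for a new edge otherwise. Since $W(N(z))=R_z-\theta_z$, these last terms sum over $u$ to at most $h\sum_{z\in N(v)}W_zR_z/4$. Hence the expected new value is at most $R_v+O(h^2)$, provided all weights are at most $h$.

To prove (ii) we may assume that initially $R_v\le4/\alpha$. Let $\tilde\E$ refer to the process in which each step is conditioned on the survival of $v$, stopped once $R_v>m^3$. Write $R_v(i)$ for the value in step $i$. Then $\tilde\E R_v(i)\le R_v+O(h)$, so this process stops with probability at most $m^{-2}$. By the choice of the weights, $v$ enters $S$ in step $i$ with probability at least
\[
(h-O(h^2))W_v\,\tilde\E\Big[\one_{\text{not stopped}}\,e^{-\frac h4\sum_{l<i}R_v(l)}\Big]\ge hW_v\big(e^{-ih\hat R_v/4}-m^{-2}-O(h)\big),
\]
by Jensen's inequality. For terminals there is a further factor $\theta_v/R_v(i)\le1$ in the expectation. Since $e^{-y}/x$ is convex, the main term becomes $(\theta_v/\hat R_v)e^{-ih\hat R_v/4}$. Summing over $i$ gives (ii).

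Let $m'=\lceil100/\alpha'\rceil$. Call $v$ tame if it enters $S$ within $m'/h$ steps and $R_v$ never exceeded $m'^3$. The same estimates with $m'$ give the statements about tame vertices.
\end{proof}

We will average these bounds over colors. If $W,R\ge0$ are random and $\E[WR]\le r\,\E W$ with $r\ge2$, then comparison with the tangent line of $x^{-i}$ at $r$ gives
\begin{equation}\label{eq:jensen}
\E[W/\max\{R,1\}^i]\ge\E W/r^i\qquad(i=1,2).
\end{equation}

\subsection{A partial orientation}

For $z\in B_Q$, let $D(z,Q)$ be the set of $v\in A_Q\setminus N(z)$ whose other node $Q'$ satisfies $|N(z)\cap A_{Q'}|<\xi t$. By Observation \ref{obs}(i), this omits $O(\nu t/\xi)$ vertices of $A_Q\setminus N(z)$, and none unless $z$ is ample. Let $\cD$ consist of those of the following sets which have size at least $t/\log t$:
\begin{itemize}
\item the sets $A_Q$ and $D(z,Q)$;
\item the set of simple vertices of $A_Q$;
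\item the set of simple vertices of $A_Q\setminus N(z)$, where $z$ has a neighbor in $A_Q$.
\end{itemize}

We will partition $A$ into monochromatic \emph{units} of three kinds.
\begin{itemize}
\item An \emph{arc} is one vertex (a \emph{single}), or two or three parallel twins. One of its nodes is its \emph{base} and the other is its \emph{head}.
\item A \emph{couple} is a pair of nonadjacent simple vertices with a common node, its base. The other two nodes are its heads.
\item A \emph{flexible} vertex is simple, and has a \emph{share} $1/2+O(\xi)$ at each of its nodes. The two shares sum to $1$.
\end{itemize}
The \emph{load} $\ell_Q$ is the number of units with base $Q$ plus the sum of the shares at $Q$.

Every node which is not rich will have $\lfloor t/10\rfloor$ designated flexible vertices, its \emph{outlets}. A \emph{test set} is either a single node, or the set of all nodes with an outlet leading to a given node. Test sets have size at most $3t$.

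\begin{proposition}\label{prop:orient}
There are an absolute constant $\kappa>0$, a partition into units, a choice of outlets, and numbers $Y_Q,Z_Q$ such that:
\begin{enumerate}
\item Each $D\in\cD$ with $D\subseteq A_Q$ contains $\Omega(|D|)$ singles with base $Q$, and $O(\sqrt\xi\,t)$ vertices of $A_Q$ are in couples.
\item $Y_Q\ge1+I_Q+m_Q$, and $Y_Q=O(\xi t)$ if $Q$ is not rich.
\item $\ell_Q\le|A_Q|/s_Q+e(B_Q)-\kappa Y_Q+Z_Q$.
\item $|Z(T)|=o(Y(T)+t)$ for every test set $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Fractional loads.} Let $v$ be simple with nodes $Q,Q'$. Let $n_{v,Q}$ be the number of other simple vertices of $A_Q$ not adjacent to $v$. Let $j_{v,Q}$ be the number of twins and guests of $Q$ not adjacent to $v$, plus $|B_Q\cap B_{Q'}|$. Put $n=n_{v,Q}+n_{v,Q'}+j_{v,Q}+j_{v,Q'}$. Counting the neighbors of $v$ gives
\[
t(s_Q+s_{Q'})\le4t-1-\iota_v+n .
\]
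Let $\alpha_{v,Q}=1/s_Q+(j_{v,Q}+n_{v,Q'})/t$. By \eqref{eq:hm},
\[
y_v:=\frac{\alpha_{v,Q}+\alpha_{v,Q'}-1}2\ge\frac{1+\iota_v+3n}{8t}+\frac{(s_Q-2)^2+(s_{Q'}-2)^2}{18}.
\]
The numbers $x_{v,Q}=\alpha_{v,Q}-y_v$ and $x_{v,Q'}=\alpha_{v,Q'}-y_v$ sum to $1$ and equal $1/2+O(\xi)$. Also $(x_{v,Q}-1/2)^2=O(y_v)$.

Charge $x_{v,Q}$ to $Q$ for each simple $v\in A_Q$, and $3/8$ for each twin. Below, sums over $v$ run over the simple vertices of $A_Q$. We have $\sum_vj_{v,Q}/t\le e(B_Q)+2\xi m_Q$, since a guest lies in $B_Q\cap B_{Q'}$ for at most $33$ simple $v$, and is then ample. So the charge of $Q$ is at most
\begin{equation}\label{eq:charge}
|A_Q|/s_Q+e(B_Q)+N'_Q/t-\sum_vy_v-m_Q/9,\qquad\text{where }N_Q'=\sum_vn_{v,Q'} .
\end{equation}
Note that $\sum_vy_v+m_Q/9\ge1/32$. Put $N_Q=\sum_vn_{v,Q}$.

\textbf{Couples.} Give each node $Q$ a set of $\lceil10^5N_Q/t\rceil$ tokens, and let it make $\lfloor1000N_Q'/t\rfloor$ requests. A request chooses uniformly one of the $N_Q'$ pairs $(v,u)$ counted by $N'_Q$, and a uniform token of the common node of $u$ and $v$. It is bad if two requests share a vertex or a token, or if $\lceil\sqrt\xi|D|/2\rceil$ given requests all meet some $D\in\cD$.

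Each vertex is chosen $O(\xi)$ times in expectation, and each token at most $1/100$ times. So for each request, bad events of the first kind contribute less than $1/4$ to the sum in the local lemma, and those of the second kind contribute $t^{-\omega(1)}$. Avoid them all and make the chosen pairs couples.

Now charge a vertex in a couple $1/2$ at the base and $0$ at its other node. Each request of $Q$ lowers the charge of $Q$ by at least $0.49$. This cancels the term $N_Q'/t$ in \eqref{eq:charge}, unless that term is less than $1/1000$. The couples with base $Q$ raise its charge by $O(\xi)(N_Q/t+1)$. Put
\[
Y_Q=1+I_Q+m_Q+\sum_v(x_{v,Q}-1/2)^2 .
\]
Then (ii) holds, and the charge of $Q$ is at most $|A_Q|/s_Q+e(B_Q)-\kappa Y_Q$ for an absolute $\kappa>0$.

\textbf{Outlets.} Make each remaining simple vertex flexible with probability $1/2$, with shares $x_{v,Q}$. Very likely every node which is not rich gets $t/10$ flexible vertices, from which we choose its outlets, and a third of each $D\in\cD$ remains unassigned.

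\textbf{Arcs.} Decompose the unassigned simple edges of $H$ into cycles and paths so that each node is an end of at most one path. On each of these, mark off as many disjoint runs of $\sqrt t$ consecutive nodes as possible. By Hall's theorem we can cut at one node of each run, using no node more than $3\sqrt t$ times. We obtain pieces of length $O(\sqrt t)$, with $O(\sqrt t)$ ends at each node.

Independently, orient each piece forwards with probability $1/4$ and backwards with probability $1/4$, making its edges singles. Otherwise make its edges flexible with shares $2x_{v,Q}-1/2$. Split each class of parallel twins into groups of two or three. Each group becomes one arc with probability $1/2$ and a set of singles otherwise, and these arcs get independent uniform orientations.

Statement (i) is very likely by Hoeffding's inequality. The expected load is at most the charge, so (iii) holds with $Z_Q=\ell_Q-\E\ell_Q$. A piece passing through $Q$ along $u,v$ contributes either $1$ or $2x_{u,Q}+2x_{v,Q}-1$ to $\ell_Q$. By Cauchy--Schwarz, the squares of the effects of all pieces and groups on $Z(T)$ sum to $O(\sqrt t\,Y(T))$. So (iv) is very likely too.
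\end{proof}

\subsection{Precoloring}

We next precolor some singles. This will ensure that monochromatic paths in $H$ are short, and it will compensate guests for their non-neighbors. Let $\lambda=\log^4t$ and $q=1-3p$. Partition the colors into sets $C_1,C_2,C_3$ with $|C_1|=\gamma t$ and $|C_3|=\gamma't$. Make the following choices independently.

Each node gets a sequence of $\lambda$ independent uniform colors, its \emph{hubs}. Every other color has \emph{type} $1$, $2$, or $3$ at that node with probability $p$ each, and no type otherwise. Let $P_Q$ be the set of hubs and typed colors of $Q$.

Each single is put in class $0$, $1$, or $2$ with probabilities $p^2$, $1/2$, $p^2$, and in class $3$ otherwise. Some singles get a color as a \emph{label}:
\begin{itemize}
\item A simple single of class $0$ gets the first hub of its head which is also a hub of its base, if there is one.
\item A simple single of class $1$ picks a uniform index $i\le\lambda$ and gets the $i$th hub of its head.
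\item A single of class $2$ gets a uniform color.
\end{itemize}
A labeled vertex \emph{clashes} if an irregular neighbor has the same label. A color of type $1$ at $Q$ is an \emph{anchor} of $Q$ if $Q$ is thick or the color labels a class $1$ single with base $Q$. Let $\Lambda_Q$ be the set of anchors.

A labeled single \emph{proposes} its label $c$ in the following cases:
\begin{itemize}
\item it has class $0$;
\item it has class $1$ and $c$ is an anchor of its base;
\item it has class $2$, the color $c$ has type $2$ at its base and is an anchor of its head, and no other class $2$ single with that base has label $c$.
\end{itemize}
In every case $c\in P_Q$ for both of its nodes $Q$.

For $z\in B$, let $L_z$ be the set of colors which lie in $P_Q$ for no node $Q$ of $z$ and are proposed by no neighbor of $z$. Let $S_{Q,c}$ be the set of class $3$ singles with base $Q$ whose head has $c$ as an anchor. Call $(Q,c)$ \emph{spoiled} if $c$ has a type at $Q$ and labels a clashing single of class $1$ or $2$ with base $Q$. For a small absolute constant $\kappa'>0$, call $(Q,c)$ \emph{covered} if at least $\kappa'pt/2$ vertices of $S_{Q,c}$ have an irregular neighbor proposing $c$.

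\begin{lemma}\label{lem:pre}
The following are very likely.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item For any $k\le200$ nodes within distance $10$ of one vertex, the proportion of $C_i$ outside their sets $P_Q$ is $q^k+o(1)$. The proportion of $C_i$ proposed by irregular neighbors of $z\in B$ is $O(px_z)+o(1)$.
\item For each node $Q$ and each set $C$ of at least $\mu t$ colors, all but $\mu t$ vertices of $A_Q$ have an other node $Q'$ with $|\Lambda_{Q'}\cap C|=\Omega(p|C|)$. For any neighbors $Q',Q''$ of $Q$ in $H$, there are $\Omega(p^3t)$ colors of $\Lambda_{Q'}\cap\Lambda_{Q''}$ with type $3$ at $Q$.
\item If $Q$ is not rich, then $|S_{Q,c}|\ge\kappa'pt$ and $|S_{Q,c}\setminus N(z)|\ge4\beta t$ for all $c$ and all $z\in B\setminus B_Q$. If $Q$ is rich, then $|S_{Q,c}|\ge\kappa'pt$ for all but $\mu t$ colors.
\item There are sets $L(z,Q)\subseteq C_2$ of size $\Omega(p^4|D(z,Q)|)$, for $D(z,Q)\in\cD$, with the following properties. Each $c\in L(z,Q)$ is proposed by a class $2$ single with base $Q$ and by no neighbor of $z$. It is not in $P_{Q'}$ for any other node $Q'$ of $z$. It lies in such a set for $O(\sqrt\varepsilon\,t)$ neighbors of $z$.
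\item For each test set $T$, there are $O(p)I(T)+o(t)$ spoiled or covered pairs $(Q,c)$ with $Q\in T$. Each color is a hub of at most $5\lambda$ nodes of $T$.
\item Each hub of a node $Q$ which is not thick labels $\Omega(p^2\lambda)$ class $0$ singles with base $Q$. Each class $0$ single shares its label with $O(\xi\lambda)$ irregular neighbors of class $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the inequalities of Chernoff and McDiarmid throughout. The following facts are very likely. The classes divide the singles of Proposition \ref{prop:orient}(i) in about the expected proportions. Each index is picked by at most $5t/\lambda$ singles with a given head. No color occurs more than $\log t$ times in a sequence of hubs. Each color is a hub of $O(\lambda)$ neighbors of any node, and of at most $5\lambda$ nodes of any test set. If $Q$ is not thick, then each color is a hub of the heads of $\Omega(\lambda)$ simple class $1$ singles with base $Q$, and of $\Omega(p^2\lambda)$ such singles of class $0$.

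Given the classes and hubs, the sets $\Lambda_Q$ are therefore independent, and each contains any given color other than a hub with probability $\Omega(p)$. Each $\Lambda_Q$ depends on $O(t)$ variables, any one of which affects at most two colors.

(P1) The first statement is immediate. For the second, class $2$ contributes a proportion $O(p^2x_z)+o(1)$. Class $0$ contributes $o(1)$, since $k$ distinct colors label class $0$ neighbors of $z$ with probability at most $(4\lambda^2)^k/k!$. Exposing the hubs after the indices shows that at most $x_z|C_i|+o(t)$ irregular neighbors of class $1$ have labels in $C_i$. Now expose the types, which are independent for different colors.

(P2) For fixed $C$, each $Q'$ fails independently with probability $e^{-\Omega(p^2\mu^2t)}$. By a union bound over all $C$, the number of failing neighbors of $Q$ is always at most a constant depending on $p,\mu$. Each accounts for at most $\nu t$ vertices of $A_Q$. The second statement follows from McDiarmid's inequality.

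(P3) If $Q$ is not rich, then $A_Q\setminus N(z)$ contains at least $\varepsilon t/2$ simple vertices, and these have distinct other nodes. So Chernoff's bound applies. If $Q$ is rich, apply (P2) to the set of failing colors.

(P4) Expose the labels of the class $2$ singles with base $Q$ last. Let $Q'$ be the head of such a single in $D(z,Q)$. There are $\Omega(t)$ colors of $C_2$ which would be anchors of $Q'$ if they had type $1$ there. From these, discard
\begin{itemize}
\item the hubs of the nodes of $z$;
\item the $O(p^2t)$ exposed labels of neighbors of $z$ of class $0$ or $2$;
\item the at most $\xi t$ labels of neighbors of $z$ with base $Q'$;
\item the colors labeling more than a large absolute constant number of class $1$ neighbors of $z$.
\end{itemize}
Still $\Omega(t)$ colors remain. After exposing the types, $\Omega(p^2t)$ of them have type $2$ at $Q$, type $1$ at $Q'$, and no type at any other node of $z$ or any other base of a class $1$ neighbor of $z$ with that label.

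For each neighbor $z'\in B$ of $z$, at most $33\varepsilon t$ colors are exposed labels of non-neighbors of $z'$ at its nodes. Discard the $O(\sqrt\varepsilon\,t)$ colors which arise in this way for more than $\sqrt\varepsilon\,t$ neighbors $z'$. Now expose the last labels. Each class $2$ single of $D(z,Q)$ with base $Q$ proposes one of its remaining colors with probability $\Omega(p^2)$. Let $L(z,Q)$ consist of these proposals. The last property holds because the proposer has at most $2\xi t$ non-neighbors in $B_Q$.

(P5) Fix the classes and indices, and let $X$ count the clashing singles of class $1$ or $2$ with base in $T$. The \emph{source} of such a single is its head in class $1$, and itself in class $2$. Mark each node and each class $2$ single with probability $1/2$. Let $X'$ count only those singles which have a marked source and clash with a label determined by unmarked objects. Irregular neighbors have no common node, so $X\le8\E X'$, the expectation being over the marks.

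Given the marks and the unmarked variables, $X'$ is a sum of independent terms of size at most $m=5t/\lambda$, with mean at most $I(T)$. Thus $\E e^{X'/m}\le e^{2I(T)/m}$, and by convexity the same bound holds for $X/8$. So very likely $X\le16I(T)+t/\log t$. Exposing the types gives the bound on spoiled pairs.

For covered pairs, count the irregular edges $vv'$ such that $v$ has base in $T$ and $v'$ proposes an anchor of the head of $v$. Those with $v'$ of class $0$ or $2$ number $O(p^2t)I(T)+o(t^2)$, by the choice of classes. For class $1$, the choice of indices ensures that each label occurs on $v'$ for $O(tI(T)\log t/\lambda+t\log^2t)$ of the irregular edges $vv'$ where $v$ has base in $T$. Each such edge is counted with probability at most $p^2$ over the types, independently for different labels. So the total is $O(p^2t)I(T)+o(t^2)$. Now divide by $\kappa'pt/2$.

(P6) Very likely at most $\log t$ neighbors of $Q$ share two hubs with $Q$, which gives the first statement. The simple irregular neighbors of a vertex form a subgraph of $H$ with at most $3\xi t$ edges. Retain the nodes having a given hub. A matching of size $\log t$ survives with probability at most $(\lambda^2/t)^{\log t}$, and a node of degree $d$ very likely retains at most $2d\lambda/t+\log^2t$ neighbors. So $O(\xi\lambda+\log^3t)$ edges survive.
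\end{proof}

Fix such an outcome. By (P6) and Theorem \ref{thm:hax}, for each hub $c$ of each node $Q$ which is not thick we can choose a class $0$ single with base $Q$ and label $c$, so that no two of these \emph{pointers} clash with each other.

We now shorten the paths formed by the pointers of each color. Give each pair of a node and one of its hubs an independent uniform rank in $\{1,\dots,\lambda^2\}$. Remove the pointer of $(Q,c)$ if the pointers of color $c$ lead from $Q$ through $\lambda^2$ further distinct nodes, none of smaller rank. This has probability at most $2/\lambda^2$. Afterwards, the pointers of one color lead from any node to at most $\lambda^5$ nodes.

Different colors are independent. So, by (P5), $o(t)$ pointers are removed at a given test set, except with probability $e^{-\sqrt t}$. Each such event shares variables with $t^{O(\lambda^2)}$ others, so the local lemma still applies.

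Color each remaining pointer with its label. For each unspoiled $(Q,c)$ such that a single of class $1$ or $2$ with base $Q$ proposes $c$, give color $c$ to one such single. No irregular edge is monochromatic.

Call $c$ \emph{closed} at $Q$ if it is a hub or an anchor of $Q$, or is proposed by a class $2$ single with base $Q$. Call it \emph{wasted} at $Q$ if, in addition, no single with base $Q$ received color $c$. A thick node wastes $O(pt)=O(p)m_Q$ colors. Writing $U_Q$ for the number of colors wasted at $Q$, we have
\begin{equation}\label{eq:waste}
U(T)\le O(p)Y(T)+o(t)\quad\text{for every test set }T.
\end{equation}

\subsection{Coloring $B$}

Once $B$ is colored, call $c$ \emph{blocked} at $Q$ if fewer than $\beta t$ vertices of $S_{Q,c}$ have no irregular neighbor of color $c$. Let $U'_Q$ be the number of colors blocked at $Q$.

\begin{proposition}\label{prop:B}
There are a coloring of $G[B]$ with bounded clustering, an assignment of some monochromatic components to nodes (at most one node each), sets of colors $F_Q\supseteq P_Q$, and numbers $Z'_Q$ with $|Z_Q'|\le\eta t$, such that:
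\begin{enumerate}
\item The color of each $z$ lies in $L_z$ or in some $L(z,Q)$.
\item If $c\in F_Q\setminus P_Q$, then every component of color $c$ meeting $B_Q$ is assigned to $Q$.
\item $|F_Q|\ge|A_Q|/s_Q+e(B_Q)-Z_Q'$.
\item $Z'(T)\le o(t)$ and $U'(T)\le O(p)Y(T)+o(t)$ for every test set $T$.
\end{enumerate}
\end{proposition}

The proof occupies this subsection. We first define a random set $S_c$ for each $c\in C_1\cup C_2$, and then turn these sets into a coloring.

\subsubsection*{The weighted graphs}

Suppose that numbers $0.99\le w_z\le1$ are given for $z\in B$; they will be different for $C_1$ and $C_2$. For each color $c$, the weighted graph $\Gamma_c$ contains the following vertices of $B$, with the edges of $G$ between them.
\begin{itemize}
\item If $c\in L_z$, then $z$ is \emph{ordinary} and has weight $w_zq^{-k}/t$, where $k$ is its number of nodes.
\item If $c\in L(z,Q)$, then $z$ is \emph{boosted} and has weight $10^4|D(z,Q)|/(t|L(z,Q)|)=O(p^{-4}/t)$.
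\end{itemize}
These cases are mutually exclusive. Let $\theta_z$ be $1/\log t$ plus the sum of $a_Q$ over the light nodes $Q$ of $z$ with $c\notin P_Q$. For each heavy node $Q$ with $c\notin P_Q$, add a clique of $t$ new vertices, the \emph{ghosts} of $Q$, and join them to the guests of $Q$. They have equal weights summing to $s_Q-b_Q/q$, and each has $\theta=s_Q$.

Let $\omega_z$ be the sum of the boosted weights of $z$ over all colors. Then
\begin{equation}\label{eq:omega}
10^4j_z\ge\omega_z\ge10^4e_z-O(\mu)\one_{z\text{ ample}}-o(1).
\end{equation}
If $c\in L(z,Q)$, then $Q$ contributes neither ghosts nor $a_Q$ to $R_z$. So (P4) gives
\begin{equation}\label{eq:boost}
R_z\le4.01-a_Q\le3.76 .
\end{equation}

Let $\bE$ denote the average over $c\in C_i$, where $i\in\{1,2\}$. Let $W_z^\circ$ be the weight of $z$ when it is ordinary, and $0$ otherwise. Put $\hat w_z=w_z$ for $C_1$ and $\hat w_z=w_z+1.01\omega_z$ for $C_2$; we will have $\hat w_z\le1$. We claim that
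\begin{equation}\label{eq:r}
\begin{gathered}
t\bE W_z^\circ\ge w_z(1-O(px_z))-o(1)\quad\text{and}\quad\bE[W_z^\circ R_z]\le r_z\bE W_z^\circ,\quad\text{where}\\
r_z=4+e_z-\frac{x_z}4-p(\sigma_z-e_z)-\frac1t\sum_{u\in N(z)\cap B}(1-\hat w_u)+O(\eta).
\end{gathered}
\end{equation}
To see this, condition on $c\notin P_Q$ for all nodes $Q$ of $z$. By (P1), a neighbor $u$ sharing $k$ nodes with $z$ then has mean weight at most $(\hat w_uq^{-k}+o(1))/t$. For a heavy node $Q$ of $z$, the ghosts have total weight $a_Q-(1/q-1)b_Q$. This cancels the factors $1/q$, with $(1/q-1)|B_Q\setminus N(z)|/t$ to spare. Light nodes cause an error $O(\eta)$. The sum of the $a_Q$ is $|N(z)\cap A|/t-x_z+j_z$, apart from overlaps between nodes. These overlaps cause an error $O(\nu)$, and only when $z$ is ample. Finally, removing the colors proposed by irregular neighbors costs a factor $1-O(px_z)-o(1)$. This proves \eqref{eq:r}.

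Similarly, let $Q$ be heavy and let $d_Q=\frac1t\sum_{z\in B_Q}(1-\hat w_z)$. Given $c\notin P_Q$, the mean of $R$ at a ghost of $Q$ is at most $2s_Q-d_Q+o(1)$. Call $c$ \emph{free} at $Q$ if $c\in P_Q$ or some ghost of $Q$ is terminal in $S_c$. At most one ghost of $Q$ is terminal. So if $S_c$ is obtained from $\Gamma_c$ by Lemma \ref{lem:sample} with $\alpha=1/L$, then by \eqref{eq:jensen} the expected proportion of free colors is at least
\begin{equation}\label{eq:free}
3p+\frac{4s_Q(qs_Q-b_Q)}{(2s_Q-d_Q)^2}-O(1/L)\ge\frac{a_Q}{s_Q}+\frac{d_Q}{20}-O(1/L).
\end{equation}

Say that $z$ has \emph{yield} $m$ on a set of colors if the following two bounds hold, with sums over that set.
\begin{itemize}
\item $\sum_c\PP(z\in S_c)\ge m$.
\item If $z$ has exactly one light node $Q$, then $\sum_c\PP\big(z\in S_c\text{, and $z$ is terminal or }c\in L(z,Q)\big)\ge a_Qm/4$.
\end{itemize}

\subsubsection*{The colors of $C_2$}

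Let $\delta_*=\gamma\tau\delta^{13}/3$. For $C_2$ take $w_z=1-1.01\omega_z-30e_z-\delta_*$, and obtain $S_c$ from Lemma \ref{lem:sample} with $\alpha=1/L$ and $\alpha'=\psi$. By \eqref{eq:jensen}, the colors in which $z$ is ordinary give yield
\[
|C_2|\,\bE W_z^\circ\min\{4/r_z,16/r_z^2\}-O(1/L).
\]
By \eqref{eq:boost}, those in which it is boosted give yield $1.05\omega_z$. We substitute \eqref{eq:omega} and \eqref{eq:r}, and absorb the $O(\mu)$ term using Observation \ref{obs}(iv). This shows that on $C_2$ the vertex $z$ has yield
\begin{equation}\label{eq:y2}
1-\gamma-\delta_*+100e_z+p\sigma_z/10-O(\eta).
\end{equation}

\subsubsection*{The colors of $C_1$}

The next lemma uses the definition of $B$ to make a small gain at every vertex.

\begin{lemma}\label{lem:gain}
For a suitable choice of the $w_z$, there are random sets $S_c\subseteq V(\Gamma_c)$ with terminals, for $c\in C_1$, such that:
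\begin{enumerate}
\item Each component of $\Gamma_c[S_c]$ has bounded order and at most one terminal.
\item Every $z\in B$ has yield $\gamma(1+\tau\delta^{13}-O(\sigma_z))$ on $C_1$.
\item The expected proportion of $C_1$ which is free at a heavy node $Q$ is at least $a_Q/s_Q-O(\tau^2b_Q+1/L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
No vertex is boosted in these colors, so $R_v\le5$ throughout $\Gamma_c$. We make one preliminary step and then apply Lemma \ref{lem:sample} with $\alpha=1/L$ to what remains.

\textbf{The preliminary step.} Call $z\in A_0\setminus A$ \emph{biased} if $K^+(z)$ was discarded. We define \emph{regions} $X$, with weights $m_X$ and functions $f_X$ supported on $X\cap B$.
\begin{itemize}
\item For $x\in V(\Gamma_c)$, take $X=N[x]$, $m_X=W_x$, and $f_X(z)=W_z/R_z$ for $z\in N(x)\cap B$.
\item For a discarded core $K$, let $X$ be its set of members, $m_X=1$, and $f_X(z)=\delta^{12}W_z$ when $K^+(z)=K$.
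\end{itemize}
Take a Poisson process of \emph{moves}, each of which is a set $Z\subseteq B$. The move $\{z\}$ has intensity $\tau W_z\theta_z/R_z$ and is called closing. For each region $X$ and each $M\in\{L^2,L^4,\dots,L^{2L}\}$ there are also moves of total intensity $\tau m_X/(LM)$, in which each $z$ joins $Z$ independently with probability $Mf_X(z)$.

A move deletes $N[Z]$. A vertex of $Z$ enters $S_c$ if no other move deletes it, as a terminal if the move is closing. Thus (i) holds.

Put $\phi_z=1+\delta^{12}$ for biased $z$, $\phi_z=1$ for other $z\in B$, and $\phi_z=0$ for ghosts. The moves containing $z$ have total intensity $\tau\phi_zW_z$. Let $\tau k_v$ be the intensity of moves deleting $v$, and $\tau k_{uv}$ the intensity of moves deleting both $u$ and $v$. Then $k_v=O(1)$, and $k_v=O(b_Q)$ for a ghost of $Q$. Give each survivor the weight $W_v'=W_v\exp(\tau k_v-\tau\phi_vR_v/4)$. Given that $v$ survives,
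\begin{equation}\label{eq:new}
\E R_v'=\theta_v+\sum_{u\in N(v)}W_u\exp(\tau k_{uv}-\tau\phi_uR_u/4).
\end{equation}

We claim that the regions contribute to $\sum_{u\in N(v)}W_uk_{uv}$ at most
\begin{equation}\label{eq:reg}
\sum_{X\not\ni v}m_X\sum_{z\in N(v)}f_X(z)\,W\big((N(z)\cap N(v))\setminus X\big)+O(1/L).
\end{equation}
Let
\[
h_X=\one_X(v)+f_X(N[v])+\sum_{u\in N(v)}W_u\big(\one_X(u)+f_X(N[u])\big),
\]
and note that $\sum_Xm_Xh_X=O(1)$. The pairs $(X,M)$ with $Mh_X\ge L$ have total intensity $O(\tau/L)$. For each $X$, at most one $M$ satisfies $1/L<Mh_X<L$, and it contributes $O(m_Xh_X/L)$. If $Mh_X\le1/L$, then $v\notin X$. These $M$ contribute $O(m_Xh_X/L)$ through vertices $u\in X$ or through deletions of $u$ and $v$ by different vertices of $Z$. What is left is counted in \eqref{eq:reg}, apart from an $o(1)$ contribution of moves containing $u$ or $v$. This proves the claim.

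Write $c_{zv}=W(N(z)\cap N(v))$. Let $D_{zv}$ be the sum of $W_uW_x$ over adjacent $u,x\in N(z)$ with $u\in N(v)$ and $x\notin N[v]$. The closing move of $z$ and the terms of \eqref{eq:reg} for $z$ and regions of the first kind total at most
\[
W_z\frac{c_{zv}(R_z-c_{zv})-D_{zv}}{R_z}=W_z\Big(\frac{R_z}4-\frac{(R_z/2-c_{zv})^2+D_{zv}}{R_z}\Big).
\]
So \eqref{eq:new} is at most $R_v-\tau(g_v+\delta^{12}g_v')+O(\tau^2+1/L)$, where
\begin{align*}
g_v&=\frac15\sum_{z\in N(v)\cap B}W_z\big((R_z/2-c_{zv})^2+D_{zv}\big),\\
g'_v&=\sum_{\text{biased }z\in N(v)}W_z\Big(\frac{R_z}4-\one_{v\notin X_z}W\big((N(z)\cap N(v))\setminus X_z\big)\Big),
\end{align*}
and $X_z$ is the region of $K^+(z)$. For a ghost of $Q$, the error is $O(\tau^2b_Q+1/L)$, the expected weight is unchanged, and $g'_v=0$ since biased vertices have no nodes. So the calculation \eqref{eq:free} gives (iii).

For $v\in B$, let $\bar g_v,\bar g_v'$ be the averages over $C_1$ weighted by $W_v$, and put $r'_v=r_v-\tau(\bar g_v+\delta^{12}\bar g'_v)$. The factor $e^{-\tau\phi_vR_v/4}$ is decreasing in $R_v$, so it does not increase the weighted mean of $R_v$. Thus the mean of $R_v'$ weighted by $W'_v$ is at most $r_v'+O(\tau^2)$, and the mean of $W_v'$ is at least $(1-\tau\phi_vr_v/4)\bE W_v$.

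In the preliminary step, $v$ enters $S_c$ with average probability $(\tau\phi_v-O(\tau^2))\bE W_v$, and as a terminal with average probability at least $(\tau\theta_v/r_v-O(\tau^2))\bE W_v$. Adding the bounds from Lemma \ref{lem:sample} and \eqref{eq:jensen}, we find that $v$ has yield
\begin{equation}\label{eq:y1}
\gamma\big(t\bE W_v\min\{4/r'_v,16/r_v'^2\}-O(\tau^2)\big).
\end{equation}

\textbf{The vertices which gain.} From now on neighborhoods are taken in $G$. Let $B^0$ be the set of $v\in B$ with $\sigma_v\ge\delta$ or $\bar g_v\ge\delta$, where $\bar g_v$ is computed with all $w_z=1$. For $0\le i\le3$, obtain $B^{i+1}$ from $B^i$ by adding the vertices of $B$ with at least $\delta t$ neighbors in $B^i$.

\begin{claim}\label{clm}
$B\setminus B^3\subseteq A_0$.
\end{claim}

\begin{proof}[Proof of claim]
Here $o_\delta(1)$ denotes a quantity which tends to $0$ with $\delta$, and ``almost all'' allows $o_\delta(t)$ exceptions. A vertex $y\in B\setminus B^0$ has at most one node, by Observation \ref{obs}(iv). Let $O_y$ be the set of its neighbors in $B$ which are not guests of this node. Then $|O_y|$ is $(4+o_\delta(1))t$ if $y$ has no node, and $(4-s_Q+o_\delta(1))t$ if it has a node $Q$.

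(a) \emph{If $y\notin B^1$ and $y\notin B_Q$, then $y$ has $o_\delta(t)$ neighbors in $B_Q$.} We may assume that $Q$ is heavy. All but $\delta t$ of these neighbors have at most $\delta t$ non-neighbors in $B_Q$. Each adjacent pair $z,u$ among them contributes to $D_{zy}$ together with all the ghosts of $Q$. So (a) follows from (P1) and $\bar g_y<\delta$.

(b) \emph{If $y\notin B^2$, then almost all $z\in O_y$ have $(2+o_\delta(1))t$ neighbors in $O_y$.} Let $z\in O_y\setminus B^1$ and weight the colors by $W_yW_z$. By (P1), a vertex $u\in (N(z)\cap B)\setminus B^0$ has mean weight $(1/q+o_\delta(1))/t$ if it shares a node with $y$ or $z$, and $(1+o_\delta(1))/t$ otherwise. Apply (a) to $y$ and $z$. We see that the mean of $R_z$ is $4+o_\delta(1)$ and the mean of $c_{zy}$ is $|N(z)\cap O_y|/t+o_\delta(1)$. Now use Jensen's inequality and $\bar g_y<\delta$.

(c) \emph{If $y\notin B^2$, then $o_\delta(t^3)$ triangles have exactly two vertices in $O_y$.} Let $x$ be the third vertex. For $x\in B\setminus N[y]$ use $\bar g_y<\delta$. For guests $x$ of the node of $y$, apply (a) to the vertices of $O_y\setminus B^1$. By (a), each $x\in A$ sends $o_\delta(t)$ edges to $O_y$ which are not irregular. Finally, $o_\delta(t^2)$ irregular edges meet $O_y$.

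Now let $v\in B\setminus B^3$. Almost all $z\in O_v$ lie outside $B^2$. For such $z$, by (a) and (b), almost all $u\in N(z)\cap O_v$ have at least $(2-o_\delta(1))t$ common neighbors with $z$. By (b) and (c) for $v$, it follows that for almost all $z\in O_v$ the set $N(z)\cap O_v$ has size $(2+o_\delta(1))t$ and contains $o_\delta(t^2)$ nonadjacent pairs. By (b) it sends $o_\delta(t^2)$ edges to the rest of $O_v$. By (c) it is therefore a core.

This core is contained in $N(v)$, so $v$ is a member of the core of our family which is close to it. If $v$ has a node, then it is also a member of that node, which is a different core. Otherwise $|O_v|=(4+o_\delta(1))t$, and a typical $z\in O_v$ outside the first core gives a second one. In both cases $v\in A_0$.
\end{proof}

Suppose $v\in B\setminus B^4$. By Claim \ref{clm}, $v\in A_0\setminus A$ and all but $\delta t$ of its neighbors are in $A_0$. Let $K$ be a discarded core of which $v$ is a member; $K^-(v)$ is one. Fewer than $t/4$ vertices have $K^-(z)=K$, so at least $1.7t$ neighbors of $v$ have $K^+(z)=K$. By (P1), each of the latter contributes at least $0.9/t$ to $\bar g_v'$, while every biased neighbor contributes at least $-2.1/t$. Members of nodes are not biased, and $O(\xi t)$ neighbors of $v$ are members of neither of its cores. Hence $\bar g_v'\ge1/2$.

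Set $w_v=1-\tau\delta^{2i+2}$ if $i$ is least with $v\in B^i$, and $w_v=1$ if $v\notin B^4$. This changes each $\bar g_v$ by $O(\tau\delta^2)$. We now read off (ii) from \eqref{eq:r} and \eqref{eq:y1}, using $|\bar g_v'|=O(1)$.
\begin{itemize}
\item If $\sigma_v\ge\delta$, then all losses are $O(\sigma_v)$.
\item Any other $v\in B^0$ gains $\Omega(\tau\delta)$ from $\bar g_v$.
\item A vertex of $B^{i+1}\setminus B^i$ gains $\Omega(\tau\delta^{2i+3})$ from the weights of its neighbors.
\item A vertex outside $B^4$ gains $\Omega(\tau\delta^{12})$ from $\bar g'_v$.
\end{itemize}
In the last three cases the gain dominates all losses other than $O(\sigma_v)$.
\end{proof}

\subsubsection*{From random sets to a coloring}

\begin{proof}[Proof of Proposition \ref{prop:B}]
\textbf{Targets.} An \emph{outcome} for $z$ is a color, possibly together with a light node of $z$ to which its component is assigned. The latter is allowed only when $z$ is terminal. The outcome is \emph{harmless} for a light node $Q$ of $z$ if it names $Q$ or its color is in $L(z,Q)$.

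We fix target probabilities for the outcomes of $z$. They total $1-\rho$, of which at most $2\gamma$ is on $C_1$. In each color, the targets of all outcomes, and of those naming a node, respect our lower bounds on $\PP(z\in S_c)$ and $\PP(z\text{ is terminal})$ respectively, reduced by a factor $1-2\gamma$ on $C_1$ and $1-1/L$ on $C_2$. On $C_2$ we take these bounds from Lemma \ref{lem:sample} with $2/L$ in place of $\alpha$. By \eqref{eq:y2} and Lemma \ref{lem:gain}, the yield after these reductions is still at least $1+\delta_*+99e_z$. So such targets exist.

We can also arrange that, for each light node $Q$ of $z$, the harmless outcomes have total target at least
\begin{equation}\label{eq:harm}
1-1/s_Q+e_z+\delta_*/4 .
\end{equation}
If $z$ has one light node, this follows from the definition of yield, since $a_Q\ge s_Q-\eta$ and $1-1/s_Q\le s_Q/4$.

Otherwise $z$ has exactly two light nodes, so $j_z\ge\xi/3$ and $\omega_z\ge9000e_z$. When $z$ is boosted, $\theta_z\ge2-2\nu$ and $R_z\le2.02$. When it is ordinary, $\theta_z\ge4-4\nu$. So the probabilities of being terminal in $C_2$ sum to at least $1.9\omega_z$ over the boosted colors, and to at least $1-1.4\omega_z$ over the ordinary ones. Put target $1.5\omega_z$ on boosted colors, naming the other light node. Put the rest on ordinary colors, naming each light node equally often. This gives \eqref{eq:harm}.

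\textbf{Rounds.} Order the colors with $C_1$ first. The first round uses $C_1$, and each later round uses $\gamma''t$ colors of $C_2$. Let $\rho_z(c)\ge\rho$ be $1$ minus the total target of $z$ before color $c$, and let $\rho_z$ be its value at the start of the current round. Let $V$ be the set of vertices of $B$ which are uncolored at that time.

The sets $S_c$ of a round are sampled independently. In the first round we use Lemma \ref{lem:gain}. In later rounds we restrict $\Gamma_c$ to $V$ and the ghosts, replace $W_z$ by $W_z/\rho_z$ for $z\in V$, and use Lemma \ref{lem:sample} as before. We maintain that
\begin{equation}\label{eq:inv}
\sum_{z\in V}h(z)/\rho_z=h(B)+o(h(B)+t)
\end{equation}
for a family of nonnegative functions $h$ fixed in advance. Each $h$ is at most a constant independent of $t$ and is supported within constant distance of a vertex, and polynomially many are needed near each vertex. The family consists of the functions used below, including their products with the target probabilities of each round.

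Take $h=tW\one_{N(v)}$ in \eqref{eq:inv}, for each color and each $v$, ghosts included. This shows that the restriction and rescaling change $R_v$ by $o(1)$. Therefore, by flipping coins, we can let $z\in V\cap S_c$ \emph{accept} outcomes of color $c$ so that each is accepted with overall probability exactly its target divided by $\rho_z(c)$. Here we use $\rho_z(c)/\rho_z\ge1-2\gamma$ in the first round and $\rho_z(c)/\rho_z\ge1-1/L$ later.

Each vertex takes the first outcome it accepts. So $z\in V$ takes each outcome of the round with probability equal to its target divided by $\rho_z$, and the left side of \eqref{eq:inv} is preserved in expectation. After the first round, we choose the coins to prefer the cases in which $z$ is tame. By Lemma \ref{lem:sample}(ii), $z$ then accepts $c$ without being tame with probability $O(\psi W_z/\rho_z)$.

Very likely $h(S_c\cap B)\le(h(B)/t+1)\log^5t$. This follows from Lemma \ref{lem:sample}(iii) and Chernoff's bound. For the preliminary step, first condition on the regions of the moves; very likely each vertex lies in at most $\log^2t$ of them. Truncating at this value, we may apply McDiarmid's inequality with one variable for each color. It shows that any quantity which color $c$ affects by at most a constant times $h(S_c\cap B)$ is very likely within $o(h(B)+t)$ of its mean. This maintains \eqref{eq:inv}, and it applies to the sums over test sets below. The number of free colors at a heavy node is concentrated as well.

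After the last round, \eqref{eq:inv} shows that each vertex has at most $5\rho t$ uncolored neighbors in $B$. By (P1), $|L_z\cap C_3|\ge\gamma't/2$. So we can finish by a greedy proper coloring from these lists. The clustering is bounded and (i) holds.

\textbf{The sets $F_Q$.} For heavy $Q$, let $F_Q$ be the set of free colors. If a ghost of $Q$ is terminal in $S_c$, assign to $Q$ all components of color $c$ meeting $B_Q$. These lie in the component of that ghost in $\Gamma_c[S_c]$, which has no other terminal. So no component is assigned twice. By \eqref{eq:free} and Lemma \ref{lem:gain}(iii),
\[
|F_Q|\ge\frac{|A_Q|}{s_Q}+\frac{1-\gamma-\gamma'}{20}\sum_{z\in B_Q}(30e_z+\delta_*)-O(\gamma\tau^2|B_Q|+\gamma't).
\]
Since $|B_Q|\ge\eta t$, we may take $Z_Q'=0$.

For light $Q$, let $F_Q$ consist of all colors except those of the guests whose outcomes are not harmless for $Q$, including the guests colored from $C_3$. Let $Z'_Q$ be the number of these guests minus $\sum_{z\in B_Q}(1/s_Q-e_z)$. Then (ii) and (iii) hold. By \eqref{eq:harm}, each guest contributes at most $-\delta_*/4$ to the mean of $Z'_Q$. This absorbs the deviation and gives $Z'(T)\le o(t)$.

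\textbf{Blocked colors.} If $Q$ is rich, set aside the exceptional colors of (P3) and the colors of the vertices in Observation \ref{obs}(iii). These number at most $2\mu t\le pY_Q$. Also set aside the covered pairs, using (P5). For every remaining pair $(Q,c)$ we have $|S_{Q,c}|\ge\kappa'pt$, and no vertex of $B$ of color $c$ is an irregular neighbor of more than $|S_{Q,c}|-4\beta t$ vertices of $S_{Q,c}$.

Let $f_z$ be the number of irregular neighbors of $z\in B$ in $A_Q$, divided by $t$. Then $f(B)\le I_Q=O(\xi t)$. Let $C^*$ be the set of colors whose precolored vertices have at least $\beta t$ irregular neighbors in $A_Q$. Then $|C^*|\le I_Q/\beta$. Call $z\in B$ \emph{wild} unless it took a color of $C_2$ while tame, and let $T_c$ be the set of tame vertices of $S_c\cap B$ for $c\in C_2$. If $c$ is blocked at $Q$, then one of the following holds:
\begin{itemize}
\item the wild vertices of color $c$ have $\sum f_z\ge\beta$;
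\item $c\in C^*$ and $f(T_c)\ge\beta$;
\item $f(T_c)-\max_{z\in T_c}f_z\ge\beta$, and so the sum of $f_zf_{z'}$ over distinct $z,z'\in T_c$ is at least $\beta^2$.
\end{itemize}

Summed over a test set $T$, the first case occurs $O(\psi/\beta)I(T)+o(t)$ times. For the others, let $I'=\sum_{z\in V}f_z/\rho_z$, which is $O(\xi t)$ by \eqref{eq:inv}, and let $K=O(k(\psi)p^{-4})$. By Lemma \ref{lem:sample}(iii), the second case has probability at most $KI'/(\beta t)$ for each $c\in C^*$, and the third has probability at most $(KI'/(\beta t))^2$ for each $c$.

We sum these bounds over $c$ and $Q\in T$ using \eqref{eq:inv}. Since $\xi\ll1/K,\beta$, the total is at most $pI(T)+o(t)$. The concentration estimate applies, with $h$ equal to the sum of the functions $f$ over $Q\in T$. This proves (iv).
\end{proof}

\subsection{Theorem \ref{thm:main}}

It remains to complete the orientation of $H$ and to color the units.

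\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Completing the orientation.} Define the \emph{capacity} of $Q$ to be the integer $|F_Q|-U_Q-U_Q'$. Let
\[
X_Q=Z_Q+Z_Q'+U_Q+U_Q'-\kappa Y_Q/2 .
\]
By Propositions \ref{prop:orient} and \ref{prop:B}, the load of $Q$ exceeds its capacity by at most $X_Q-\kappa Y_Q/2$. Together with \eqref{eq:waste}, they also give $X(T)\le o(t)$ for every test set $T$, and $|X_Q|\le t/100$ if $Q$ is not rich.

Each node $Q$ which is not rich now moves an amount $X_Q/\lfloor t/10\rfloor$, possibly negative, from its share of each outlet to the share of the other node. All shares stay in $[0,1]$. By the definition of test sets, each node receives at most $o(1)$ in total. If $Q$ is not rich, its excess is now at most $o(1)-\kappa/2<0$. If $Q$ is rich, it is at most $o(t)-\kappa\xi t/2<0$.

So the shares form a fractional assignment of the flexible vertices to nodes which respects the capacities. By the integrality of bipartite flows, we can make every flexible vertex a single so that no load exceeds its capacity.

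\textbf{Matching units to colors.} Let $\mathcal C_Q$ be the set of colors of $F_Q$ which are neither closed nor blocked at $Q$. Every closed color is either wasted or used by a precolored single with base $Q$. Hence at most $|\mathcal C_Q|$ uncolored units have base $Q$. Add dummy units to obtain a set $\mathcal U_Q$ of exactly $|\mathcal C_Q|$ units.

The \emph{list} of a unit of $\mathcal U_Q$ consists of the colors of $\mathcal C_Q$ which are anchors of all its heads and do not yet appear on an irregular neighbor. A dummy has list $\mathcal C_Q$. By (P3) and $I_Q=O(\xi t)$, only $O(\xi t/p)$ colors are blocked at $Q$. Each unit has $O(\xi t)$ irregular neighbors. So (P2), Proposition \ref{prop:orient}(i), and the definition of blocked colors give the following.
\begin{enumerate}[label=(\alph*)]
\item Every list has $\Omega(p^3t)$ colors.
\item Every color of $\mathcal C_Q$ is in at least $\beta t$ lists.
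\item If $C\subseteq\mathcal C_Q$ and $|C|\ge\beta t$, then all but $O(\sqrt\xi\,t)$ lists contain $\Omega(p\beta t)$ colors of $C$.
\end{enumerate}
These remain true if we restrict the lists of couples to colors of type $3$ at $Q$, and we do so.

We check Hall's condition. Sets of at most $\beta t$ units satisfy it by (a). By (c), the lists of a larger set miss fewer than $\beta t$ colors. If they miss any, then by (b) the set omits at least $\beta t$ units. So each $\mathcal U_Q$ can be colored bijectively from its lists.

\textbf{Removing monochromatic irregular edges.} Any such edge joins two of the units just colored. Fix a color $c$. We remove all such edges of color $c$ without creating any of another color.

For each $Q$ with $c\in\mathcal C_Q$, let $r$ be the unit of $\mathcal U_Q$ with color $c$. A \emph{switch} at $Q$ is a pair $(x,u)$ of other distinct units of $\mathcal U_Q$. It gives color $c$ to $u$, color $\col(u)$ to $x$, and color $\col(x)$ to $r$. We require that it respects the lists, and that the new colors of $x$ and $r$ do not currently appear on their irregular neighbors. By (a)--(c), there are $\Omega(p^4\beta t^2)$ switches at $Q$.

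Two switches at different nodes \emph{conflict} if they give the same new color to the ends of an irregular edge. A switch conflicts with $O(\xi t^2)$ others. Indeed, there are $O(\xi t)$ choices for the neighboring unit, and this unit and its new color determine the node and one entry of the other switch. By Theorem \ref{thm:hax}, we can choose one switch at each of these nodes with no conflicts. Perform them simultaneously. After doing this for each color in turn, no irregular edge is monochromatic.

\textbf{The components.} Fix a color $c$. Let $H_c$ be the digraph on the nodes formed by the precolored singles of class $0$ or $1$ with color $c$, directed from base to head. Its out-degrees are at most one. Every edge of $H_c$ leads to a node with hub $c$, so at most $\lambda^5+1$ nodes can be reached from any node. Hence the weak components of $H_c$ have bounded diameter, and so bounded order.

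The \emph{head} of a vertex of $A$ is its node other than the base of its unit. If the vertex has color $c$, then $c$ is a hub or an anchor of its head. Consider two adjacent vertices of $A$ with color $c$. They share a node $Q$, and at most one unit of color $c$ has base $Q$. So either they have the same head, or one has head $Q$ and the other has base $Q$. In the second case $c$ is a hub or an anchor of $Q$, and the vertex with base $Q$ is an edge of $H_c$ joining the two heads.

Finally, suppose that $z\in B$ and $v\in A$ are adjacent and both have color $c$. Then $z\in B_Q$ and $v\in A_Q$ for some $Q$. If $c\in P_Q$, then $c\in L(z,Q)$. In that case $c$ is closed and has type $2$ at $Q$, so $v$ must be the single which proposed it, contrary to (P4). Hence $c\notin P_Q$. It follows that $Q$ is the base of $v$, that $v$ is not in a couple, and that $c\in F_Q$. By Proposition \ref{prop:B}(ii), the component of $z$ in $G[B]$ is assigned to $Q$. So each monochromatic component of $G[B]$ is joined in its own color to at most one unit, and this unit is an arc.

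Therefore, in any component of color $c$ in $G$, the heads of all vertices of $A$ lie in one weak component of $H_c$. Since $G$ has bounded degree and the coloring of $G[B]$ has bounded clustering, the component has bounded order.
\end{proof}

\section{Conclusion}

Theorem \ref{thm:main} leaves Problem \ref{prob} open for finitely many values of $\Delta$. We made no attempt to estimate $t_0$, and the proof says nothing about small $t$.

\begin{problem}
Does Theorem \ref{thm:main} hold for every $t\ge2$?
\end{problem}

The case $t=2$ is proved in \cite{HST}. The first open case is whether three colors suffice for maximum degree $9$.

For maximum degree $4t-1$, monochromatic components of linear order can be forced \cite{LMST}. So for large $t$, there is exactly one degree at which we do not know how the largest forced component grows with the number of vertices.

\begin{problem}
Does every $n$-vertex graph of maximum degree $4t-2$ have a $t$-coloring with clustering $o(n)$?
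\end{problem}

For $t=2$, this is part of the first open problem in \cite{LMST}.

\end{document}
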